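\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\PH}{\mathrm{PH}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{problem}{Problem}

\begin{document}

\title[Rigidity of Gibbs $u$-states]{Rigidity of Gibbs $u$-states for conservative partially hyperbolic diffeomorphisms}
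\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a $C^r$-generic volume preserving diffeomorphism with a strong unstable bundle, $2\le r\le\infty$, has no Gibbs $u$-state other than the volume. All its strong unstable disks equidistribute and its strong unstable foliation is minimal. There is no hypothesis on the dimension of the center, on bunching, on accessibility or on Lyapunov exponents. The exceptions have infinite codimension: the conclusions hold for \emph{every} member of a generic finite-dimensional family. We also prove that the SRB measure is the only Gibbs $u$-state of a generic transitive Anosov diffeomorphism, in any dimension, and we give an application to the non-uniformly Anosov systems studied by J. S. Costa and A. Tahzibi \cite{CT}.
\end{abstract}

\maketitle

%----------------------------------------------------------
\section{Introduction}
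%----------------------------------------------------------

The Lyapunov exponents of a conservative partially hyperbolic diffeomorphism are often studied through its strong unstable leaves. In \cite{CT}, for instance, the unstable exponents of certain derived from Anosov diffeomorphisms are bounded by measuring the growth of one unstable disk. Absolute continuity relates the volume to almost every leaf, but it gives no information on a prescribed leaf. The statistics of an arbitrary leaf are described by the Gibbs $u$-states of Ya. Pesin and Ya. Sinai \cite{PS}. These measures are the main tool in the construction of physical measures \cite{BV,BDV}, and their uniqueness is a basic hypothesis in the limit theorems of D. Dolgopyat \cite{Do}.

There may be many Gibbs $u$-states even when the volume is Bernoulli and exponentially mixing. If $A$ is a hyperbolic automorphism of $\T^2$, each strongest unstable leaf of $A\times A^2$ lies in a $2$-torus, and the product of any $A$-invariant measure with the area is a Gibbs $u$-state. Such examples are expected to be exceptional.

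\begin{problem}\label{prob}
For a typical conservative partially hyperbolic diffeomorphism, is the volume the only Gibbs $u$-state? Is every strong unstable leaf dense?
\end{problem}

A. Gogolev, I. Maimon and A. Kolmogorov \cite{GMK} made conjectures of this type for perturbations of an automorphism of $\T^3$, on the basis of numerical experiments. G. N\'u\~nez and J. Rodriguez Hertz \cite[Conjecture 1.2]{NR} conjectured that a $C^1$-generic conservative diffeomorphism of a $3$-manifold has either only zero exponents or a minimal expanding or contracting foliation. A related question concerns the systems whose Oseledets splitting is hyperbolic and dominated.

\begin{Conjecture}[\cite{CT}]\label{conj}
A non-uniformly Anosov diffeomorphism which is topologically transitive is ergodic.
\end{Conjecture}

In this work we answer both questions of Problem \ref{prob} positively, in every dimension and in every $C^r$ topology, $2\le r\le\infty$. The word ``typical'' can be taken in a strong sense, since a generic family with finitely many parameters contains no exception at all. It follows that, in the presence of a strong unstable bundle, Conjecture \ref{conj} holds outside a set of infinite codimension, and transitivity need not be assumed there. We do not settle that conjecture for every diffeomorphism. The precise statements are in Section \ref{sec:statements}.

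Previous answers to Problem \ref{prob} mostly concern a one-dimensional center. S. Alvarez, M. Leguil, D. Obata and B. Santiago \cite{ALOS} proved that, near conservative Anosov diffeomorphisms of $\T^3$ with expanding center, a fully supported ergodic Gibbs $u$-state is the SRB measure unless the strong bundles are jointly integrable. The works \cite{Ka,EPZ,BEFR} derive additional invariance of Gibbs $u$-states from quantitative non-integrability conditions. Minimality with one-dimensional center was studied by C. Bonatti, L. D\'iaz and R. Ures \cite{BDU} and by A. Avila, S. Crovisier and A. Wilkinson \cite{ACW3}. S. Crovisier and R. Potrie \cite{CP} recently obtained it $C^1$-generically for conservative diffeomorphisms with one-dimensional center. They ask for $C^r$ versions of their results, and they mention work in preparation on Gibbs $u$-states in dimension three.

Our method does not use non-integrability or center exponents. We perturb at random on small balls, at three different scales. Obtaining $L^2$ densities from a random perturbation is an idea that appears in the work of M. Tsujii on surface endomorphisms \cite{Ts}. The way we do it, by looking for a step that is used only once, is borrowed from the trace method for random graphs \cite{BS}.

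%----------------------------------------------------------
\section{Definitions and Statements of Results}\label{sec:statements}
%----------------------------------------------------------

Let $M$ be a closed connected manifold of dimension $d$ and $m$ a smooth probability volume. We write $\diff^r_m(M)$ for the $C^r$ diffeomorphisms preserving $m$, and $d_0$ for the uniform distance between maps. A continuous $Df$-invariant splitting $TM=E\oplus F$ is \emph{dominated} if for some $N\geq1$ we have $2\|Df^Nv\|\le\|Df^Nw\|$ for all $x$ and all unit vectors $v\in E(x)$, $w\in F(x)$.

\begin{definition}
Fix $1\le d_u<d$. We denote by $\PH^r$ the set of $C^r$ diffeomorphisms with a dominated splitting $TM=E^{cs}\oplus E^u$ such that $E^u$ has dimension $d_u$ and is uniformly expanded. We put $\PH^r_m=\PH^r\cap\diff^r_m(M)$.
\end{definition}

No uniformly contracted bundle is required. The bundle $E^u$ is tangent to the strong unstable foliation $W^u$, which is \emph{minimal} if all its leaves are dense. A \emph{Gibbs $u$-state} of $f\in\PH^2$ is an invariant probability whose conditional measures along $W^u$ are absolutely continuous. Let $\Leb_{x,s}$ be the normalized volume of the ball of radius $s$ around $x$ in the leaf $W^u(x)$.

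\begin{definition}
We say that $f\in\PH^2$ \emph{equidistributes towards} a probability $\mu$ if, for every $s>0$ and every continuous function $\varphi$,
$$
\lim_{n\to\infty}\ \sup_{x\in M}\Big|\int\varphi\circ f^n\,d\Leb_{x,s}-\int\varphi\,d\mu\Big|=0.
$$
\end{definition}

\begin{proposition}\label{prop:cons}
If $f$ equidistributes towards $\mu$, then:
\begin{enumerate}
\item $\mu$ is the only Gibbs $u$-state of $f$, and it is mixing;
\item on every leaf of $W^u$, Lebesgue almost every point is in the basin of $\mu$;
\item $W^u$ is minimal, provided that $\mu$ has full support.
\end{enumerate}
\end{proposition}

\begin{proof}
By Vitali's theorem, an absolutely continuous probability $\nu$ on a leaf is a limit in total variation of convex combinations of measures $\Leb_{x,s}$. Hence $f^n_*\nu\to\mu$. By dominated convergence the same holds whenever $\nu$ has absolutely continuous conditional measures. Gibbs $u$-states exist \cite{PS}, so $\mu$ is the only one, and taking $\nu\ll\mu$ gives mixing. For almost every point of any leaf, the accumulation points of the empirical measures are Gibbs $u$-states \cite[Section 11.2]{BDV}, which gives (2). If an open set has positive $\mu$-measure, then for large $n$ it meets $f^n(W^u(x))$ for all $x$. So it meets every leaf.
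\end{proof}

In particular, the sum of the Lyapunov exponents along any bundle of a dominated splitting takes the same value at almost every point of \emph{every} strong unstable leaf.

\subsection{Gibbs $u$-states of conservative diffeomorphisms}

\begin{definition}
A \emph{finite-dimensional family} is a compact subset $\K$ of $\diff^2(M)$ which, for some $k$ and all $0<\epsilon<1/2$, is covered by at most $\epsilon^{-k}$ balls of radius $\epsilon$ for $d_0$.
\end{definition}

Any family $(f_a)_{a\in[0,1]^k}$ which is $C^2$ in $(a,x)$ is an example.

\begin{maintheorem}\label{teoA}
Let $\K\subset\PH^2_m$ be a finite-dimensional family and let $r\in\{2,3,\dots,\infty\}$. There is a residual subset $\mathcal R$ of a neighborhood of the identity in $\diff^r_m(M)$ such that $H\circ f$ equidistributes towards $m$ for every $H\in\mathcal R$ and every $f\in\K$.

In particular, each of these diffeomorphisms is mixing, has $m$ as its only Gibbs $u$-state, and has a minimal strong unstable foliation.
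\end{maintheorem}

\begin{corollary}\label{cor:generic}
For $r\in\{2,3,\dots,\infty\}$, a generic $f\in\PH^r_m$ equidistributes towards $m$. For $r\in\{1,2,\dots,\infty\}$, a generic $f\in\PH^r_m$ has a minimal strong unstable foliation.
\end{corollary}

We may apply this to each $d_u$ and to $f^{-1}$. Thus all the strong foliations of a generic conservative diffeomorphism are minimal. The conjecture of \cite{NR} follows. Indeed, a $C^1$-generic conservative diffeomorphism whose exponents do not all vanish has a dominated splitting \cite{ACW1}. In dimension three one of the two bundles is a line, and this line is uniformly expanded or contracted because the volume is preserved.

\subsection{Gibbs $u$-states of Anosov diffeomorphisms}

Here no volume is preserved, and $E^u$ may be a proper subbundle, of any codimension, of the unstable bundle.

\begin{maintheorem}\label{teoB}
For $r\in\{2,3,\dots,\infty\}$, a generic transitive Anosov diffeomorphism in $\PH^r$ equidistributes towards its SRB measure. In particular, it has no other Gibbs $u$-state and $W^u$ is minimal.
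\end{maintheorem}

\subsection{Non-uniformly Anosov systems}

As in \cite{CT}, $f\in\diff^2_m(M)$ is \emph{non-uniformly Anosov} if it has a dominated splitting $E\oplus F$ whose exponents are almost everywhere negative along $E$ and positive along $F$. For these maps, uniqueness of the Gibbs $u$-state has consequences which survive dissipative perturbations.

\begin{maintheorem}\label{teoC}
Let $r\in\{2,3,\dots,\infty\}$. Every non-uniformly Anosov diffeomorphism in $\PH^r_m$ is a $C^r$-limit of non-uniformly Anosov diffeomorphisms $f$ with the following property. Every $C^2$ diffeomorphism $g$ which is sufficiently $C^1$-close to $f$, conservative or not, has an ergodic hyperbolic physical measure whose basin has full volume. In particular, $f$ is $C^1$-stably ergodic.
\end{maintheorem}

In the theorem of \cite{ACW2} on the density of stable ergodicity, the approximation is only in the $C^1$ topology, but the initial map need not be non-uniformly Anosov.

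\subsection{Regularity of the unstable foliation}\label{sec:reg}

We recall some standard facts; see \cite{BP,BDV,Do,Go}. Fix $f_0\in\PH^2$ and an adapted metric. Take a smooth splitting $\hat E^{cs}\oplus\hat E^u$ close to that of $f_0$, and narrow cone fields $\cC^{cs}$, $\cC^u$ around it. There are an open neighborhood $\U$ of $f_0$ in $\diff^2(M)$, constants $\lambda,r_0>0$, $\Lambda\geq2$, and continuous functions $a,b$ with $\lambda\le a\le\log\Lambda$ and $a-b\ge\lambda$, such that the following holds for all $g\in\U$.

\begin{itemize}
\item The maps $g^{\pm1}$ are $\Lambda$-Lipschitz and uniformly bounded in $C^2$.
\item Let $y,y'\in B(x,100r_0)$. If the chord from $y$ to $y'$ is in $\cC^u$, then so is the chord from $gy$ to $gy'$, and $d(gy,gy')\ge e^{a(x)}d(y,y')$. If the second chord is in $\cC^{cs}$, then so is the first, and $d(gy,gy')\le e^{b(x)}d(y,y')$.
\item Call a $d_u$-dimensional $C^2$ disk \emph{admissible} if it is tangent to a fixed narrower cone inside $\cC^u$ and its curvature is below a fixed large constant. Then $g$ sends admissible disks to admissible disks, and the disks in the leaves of $W^u_g$ are admissible. The usual bounded distortion estimate holds on admissible disks for arbitrary compositions of maps of $\U$.
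\end{itemize}

For $\xi\in\hat E^u(x)$ with $|\xi|\le r_0$, let $w_{g,x}(\xi)$ be the point of the local leaf $W^u_g(x)$ of the form $\exp_x(\xi+v)$, $v\in\hat E^{cs}(x)$. For nearby points $x,x'$ we identify $\hat E^u(x)$ and $\hat E^u(x')$ isometrically, by parallel transport in $\hat E^u$. Let $\nu^g_{x,s}$ be the image under $w_{g,x}$ of the uniform probability on $\{|\xi|\le s\}$. The foliation $W^u_g$ is absolutely continuous with uniformly bounded densities, so that
\begin{equation}\label{eq:ac}
\int\nu^g_{x,r_0}\,dm(x)\le Cm\qquad\text{for } g\in\U\cap\diff^2_m(M).
\end{equation}

\begin{lemma}\label{lem:spread}
Let $g_1,g_2,\ldots\in\U$ and $G_t=g_t\circ\dots\circ g_1$. Let $D$ be an admissible disk of radius $2s\le4r_0$, and let $\nu$ be a probability with density $O(s^{-d_u})$ on the concentric disk of radius $s$. If $0\le j<t$ and $se^{\lambda t}\ge r_0$, then for all $y\in M$ and $\rho>0$,
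$$
\nu\{x: d(G_tx,y)\le\rho\}\le C\rho
\quad\text{and}\quad
\nu\{x: d(G_tx,G_jx)\le\rho\}\le C\rho .
$$
\end{lemma}

\begin{proof}
Cover $G_t(\operatorname{supp}\nu)$, with bounded multiplicity, by intrinsic balls of radius $r_0/2$ contained in $G_t(D)$. On each ball the push-forward of the volume of $D$ is comparable to a multiple of the volume. The image of either set meets each ball in a set of diameter $O(\rho)$. For the second set this holds because $G_j\circ G_t^{-1}$ contracts distances on the ball by the factor $e^{-\lambda}$. Summing over the balls gives the result.
\end{proof}

\begin{lemma}\label{lem:plaque}
There is $\theta\in(0,1)$ such that, for $g,g'\in\U$ and $y=w_{g,x}(\xi)$:
\begin{enumerate}
\item if $d_0(g,g')\le\epsilon$ and $d(x,x')\le\epsilon$, with $\epsilon$ small, then $d(y,w_{g',x'}(\xi))\le C\epsilon^\theta$;
\item if $g'=g$ at the points $g^{-j}x$ and $g^{-j}y$, $1\le j\le n$, then $d(y,w_{g',x}(\xi))\le Ce^{-\lambda n}$.
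\end{enumerate}
\end{lemma}

\begin{proof}
In (1) put $n=\lfloor\log(1/\epsilon)/(3\log\Lambda)\rfloor$, and in (2) put $x'=x$. We may assume that $n$ is large. In both cases $d(g^{-j}x,g'^{-j}x')$ and $d(g^{-j}y,g'^{-j}y)$ are at most $\Lambda^{-n}$ for $0\le j\le n$. Let $y'$ be the point of the local leaf $W^u_{g'}(x')$ of the form $\exp_x(\xi+v)$, $v\in\hat E^{cs}(x)$. It lies within $C\Lambda^{-n}$ of $w_{g',x'}(\xi)$. Let $a_n$ and $b_n$ be the sums of $a$ and $b$ over $g^{-1}x,\dots,g^{-n}x$. The backward $g'$-orbits of $y$ and $y'$ follow that of $x$ for $n$ steps, and end within $Ce^{-a_n}$ of $g^{-n}x$. The chord between them stays in $\cC^{cs}$. Hence $d(y,y')\le Ce^{b_n-a_n}\le Ce^{-\lambda n}$.
\end{proof}

%----------------------------------------------------------
\section{Proof of Results}
%----------------------------------------------------------

Fix $\U$ as above. In the proof of Theorem \ref{teoA} we consider only conservative $g\in\U$ and put $\mu_g=m$. In the proof of Theorem \ref{teoB}, $\U$ consists of transitive Anosov diffeomorphisms and $\mu_g$ is the SRB measure, which depends continuously on $g$.

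Given a smooth function $\varphi$ with $|\varphi|\le1$ and $0<\eta<r_0$, let $\cO(\varphi,\eta)$ be the set of those $g$ for which there are $T\geq 1$ and $s<\eta$ with
$$
\sup_{x\in M}\Big|\int\varphi\circ g^T\,d\nu^g_{x,s}-\int\varphi\,d\mu_g\Big|<\eta .
$$
This set is open, by Lemma \ref{lem:plaque}(1).

\begin{lemma}\label{lem:crit}
Suppose that $g\in\cO(\varphi,\eta)$ for arbitrarily small $\eta$ and for all $\varphi$ in a set whose span is dense in $C^0(M)$. Then $g$ equidistributes towards $\mu_g$.
\end{lemma}

\begin{proof}
Fix $s_0$ and let $\nu_n=g^n_*\Leb_{x,s_0}$. The logarithm of the density of $\nu_n$ on its disk is Lipschitz, uniformly in $n$ and $x$. The $\nu_n$-measure of the unit neighborhood of the boundary of that disk tends to zero, uniformly in $x$. In a local frame of $\hat E^u$, for $|\xi|\le s$, the map $y\mapsto w_{g,y}(\xi)$ of the leaf is $O(s)$-close to the identity in $C^1$. Therefore $\nu_n$ and $\int\nu^g_{y,s}\,d\nu_n(y)$ differ by at most $Cs+o(1)$ in total variation. With $T$ and $s$ given by $\cO(\varphi,\eta)$, we obtain $|\int\varphi\,d\nu_{n+T}-\int\varphi\,d\mu_g|\le C\eta$ for all large $n$ and all $x$.
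\end{proof}

Theorem \ref{teoA} will be deduced from the next result.

\begin{theorem}\label{teo:main}
Let $\K\subset\U\cap\diff^2_m(M)$ be a finite-dimensional family. For all $\varphi$ and $\eta$ there are maps $H\in\diff^\infty_m(M)$, arbitrarily $C^\infty$-close to the identity, such that $H\circ f\in\cO(\varphi,\eta)$ for all $f\in\K$.
\end{theorem}

The map $H$ will be a composition of three random diffeomorphisms with very different scales. At first the finest one is sampled anew at each iteration, which gives a Markov chain. The coarsest one forces the transition densities of this chain to be moderate (Proposition \ref{prop:density}). The intermediate one then excludes almost invariant sets (Proposition \ref{prop:gap}). As a result, the chain mixes long before an orbit is likely to meet the same ball of the finest scale twice. So the finest noise can be frozen (Proposition \ref{prop:freeze}).

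\subsection{Random perturbations}

Fix an integer $q>\max\{3,2/\theta\}$, as large as we wish. Let $\rho$ be small and put $\delta=\rho^q$. Take a maximal $\rho$-separated set $\{x_c\}\subset M$. By Moser's theorem there are charts $\psi_c$ with $\psi_c(0)=x_c$ which send Lebesgue measure to a multiple of $m$. We take them uniformly bounded in every $C^k$, with $D\psi_c(0)$ an isometry.

Choose smooth divergence-free vector fields $V_z$ on $\R^d$, linear in $z\in\R^d$, supported in $B(0,5)$ and equal to $z$ on $B(0,4)$. Let the $z_c$ be independent random vectors with a fixed smooth density, supported in $B(0,10)$ and positive on the closure of $B(0,9)$. Let $h_c$ be the time-one map of $y\mapsto\delta V_{z_c}(y/\rho)$ in the chart $\psi_c$. The \emph{noise of scale $\rho$} is the composition $H$ of all the $h_c$, in a fixed order. Each point is moved by a bounded number of factors, each time by $O(\delta)$. This gives the following properties.

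\begin{enumerate}
\item[(N1)] $H\in\diff^\infty_m(M)$ is $O(\delta)$-close to the identity in $C^0$, and $O(\rho)$-close in $C^{q-1}$.
\item[(N2)] $H^{\pm1}(x)$ depends only on the $z_c$ with $d(x,x_c)\le7\rho$.
\item[(N3)] On $B(x_c,2\rho)$ we have $H(x)=\Psi_+(\Psi_-(x)+\delta z_c)$. Here $\Psi_-$ is $\psi_c^{-1}$ composed with the earlier factors, and $\Psi_+$ is $\psi_c$ followed by the later factors. On the relevant domains, $\Psi_\pm$ depend only on the $z_{c'}$ with $0<d(x_c,x_{c'})\le10\rho$.
\end{enumerate}

Let $N(x,\cdot)$ be the density of the law of $H(x)$ with respect to $m$. It is supported in $B(x,C\delta)$, and
\begin{equation}\label{eq:kernel}
c\,\delta^{-d}\,\mathbf 1_{B(x,\delta)}\le N(x,\cdot)\le C\delta^{-d},
\qquad
\|N(x,\cdot)-N(y,\cdot)\|_1\le C\,\frac{d(x,y)}{\delta}.
\end{equation}
The upper bounds follow from (N3) by conditioning on all variables but one. For the lower bound, we use (N3) on the event, of probability bounded below, that the other relevant variables are small.

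\subsection{Proof of Theorem \ref{teo:main}}

We use three independent noises $H_1,H_2,H_3$ of scales $\rho_1,\rho_2,\rho_3$, with $\delta_i=\rho_i^q$. Starting from a small $\rho_1$, define successively
\begin{gather*}
\Gamma=\delta_1^{-d-1},\qquad \rho_2=\Gamma^{-6},\qquad \epsilon=\delta_2^{2/\theta},\qquad \rho_3=\epsilon^{10(4d+3)},\\
\sigma=\delta_3,\qquad T_0=\lfloor\rho_3^{-1/10}\rfloor,\qquad n=\lceil2\lambda^{-1}\log(1/\sigma)\rceil .
\end{gather*}
All the scales are fixed powers of $\rho_1$, and $n=O(\log(1/\rho_1))$. The constants $C,c$ do not depend on $\rho_1$ or on $f\in\K$, and all the assertions are for $\rho_1$ small enough. In particular, all the perturbed maps below are in $\U$.

Given $f\in\K$ and values of $H_1,H_2$, put
$$
g=H_1\circ H_2\circ f .
$$
Consider the Markov chain $X_{t+1}=H_3^{(t)}(gX_t)$, where the $H_3^{(t)}$ are independent copies of $H_3$. We write $Q^t(x,y)$ for its transition densities, and $Qu(x)=\int Q(x,y)u(y)\,dm(y)$. The kernel $Q$ is doubly stochastic. By \eqref{eq:kernel}, it is bounded by $C\sigma^{-d}$, and $x\mapsto Q(x,\cdot)\in L^1$ is $C\sigma^{-1}$-Lipschitz.

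Fix a large integer $J$.

\begin{proposition}\label{prop:density}
There is $L=O(n)$ with the following property. For each $f\in\K$ and each value of $H_2$, with probability at least $1-\sigma^J$ in $H_1$,
\begin{equation}\label{eq:density}
\sup_{x\in M}\|Q^L(x,\cdot)\|_2^2\le\Gamma .
\end{equation}
\end{proposition}

\begin{proof}
Choose integers $p$ and then $k$, independent of $\rho_1$, such that $\delta_1^{p/2}\le\sigma^{J+2d}$ and $\rho_1^{k/2}\le\sigma^{dp+1}$. Let $\ell=(2p+k)n$ and fix $x$.

The number $\|Q^\ell(x,\cdot)\|_2^2$ is an integral over \emph{loops}, that is, pairs of paths of length $\ell$ from $x$ with a common endpoint. The integrand is the product of the $2\ell$ factors $Q(y,y')$ associated with the steps. Likewise, $\|Q^\ell(x,\cdot)\|_2^{2p}$ is an integral over $p$ loops. List the $2p\ell$ departure points of the steps, path after path, in order of time.

Put $R=100\Lambda\rho_1$. Call a point of the list \emph{isolated} if it is at distance greater than $R$ from all the others. Call it \emph{repeated} if it is within $2R$ of an earlier one. The non-repeated points are more than $2R$ apart, so each repeated point is within $R$ of at most one of them. Hence the number of non-isolated points is at most twice the number of repeated points. We split the integral in two parts.

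\smallskip
\emph{Fewer than $\ell$ repeated points.} Then each loop has an isolated point. There are at most $(2\ell)^p$ choices for the positions of one such point in each loop. Fix a choice, and fix all the points. By (N2), the $p$ factors issued from the chosen points depend on disjoint sets of variables of $H_1$, and no other factor depends on those variables. So their expectations factor out. Each expectation is at most $C\delta_1^{-d}$, by \eqref{eq:kernel} for $H_1$ and because $H_3$ preserves $m$.

Now drop the constraints on the points. Each loop has lost one step, so it consists of at most two chains attached to $x$. We integrate from their free ends and obtain $1$, since $Q$ is doubly stochastic. The expectation of this part is therefore at most $(C\ell\delta_1^{-d})^p$.

\smallskip
\emph{At least $\ell$ repeated points.} Here we fix $H_1$. Integrating over the endpoint of each loop gives a factor at most $C\sigma^{-d}$. What remains is the probability that $2p$ independent trajectories of the chain from $x$ have at least $\ell$ repeated points.

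At most $2pn$ points of the list have time smaller than $n$. So there are $k$ repeated points with times at least $n$, any two of which are on different trajectories or at least $n$ steps apart. Let $X_t$ be one of them, and condition on the list up to $X_{t-n}$. The law of $X_{t-n+1}$ has density at most $C\sigma^{-d}$ on a ball of radius $C\sigma$. Foliate a slightly larger ball by admissible disks, and apply Lemma \ref{lem:spread} to each realization of the next $n-1$ maps. We find that $X_t$ is repeated with conditional probability at most $C\ell\rho_1$. The probability in question is thus at most $(2p\ell)^k(C\ell\rho_1)^k\le\rho_1^{k/2}$. So this part is at most $(C\sigma^{-d})^p\rho_1^{k/2}\le1$.

\smallskip
Let $Y=\{x:\|Q^\ell(x,\cdot)\|_2^2>\Gamma/4\}$. By Markov's inequality, each $x$ belongs to $Y$ with probability at most $\delta_1^{p/2}\le\sigma^{J+2d}$. Hence $m(Y)\le\sigma^{2d}$ with probability at least $1-\sigma^J$. In that case, for every $x$,
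$$
\|Q^{\ell+1}(x,\cdot)\|_2\le\int Q(x,y)\|Q^\ell(y,\cdot)\|_2\,dm(y)\le\frac{\sqrt\Gamma}2+C\sigma^{-3d/2}m(Y)\le\sqrt\Gamma .
$$
We take $L=\ell+1$.
\end{proof}

\begin{proposition}\label{prop:gap}
For each $f\in\K$, with probability at least $1-2\sigma^J$ in $(H_1,H_2)$,
$$
\sup_{x\in M}\|Q^{T_0}(x,\cdot)-1\|_1\le\sigma .
$$
\end{proposition}

\begin{proof}
We first show that neighboring unstable disks have nearly the same future. Let $K=\lceil\Gamma^2\rceil$. A \emph{configuration} is a tuple $(x,x',\xi_1,\dots,\xi_K)$ with $d(x,x')\le\epsilon$, $\xi_i\in\hat E^u(x)$ and $|\xi_i|\le r_0$. We measure sets of configurations using $m\times m$ for $(x,x')$ and independent uniform probabilities for the $\xi_i$. Put
$$
y_i=w_{g,x}(\xi_i),\qquad y_i'=w_{g,x'}(\xi_i).
$$

Choose measurably, and independently of $H_2$, a center $x_{c_i}$ of the noise $H_2$ within $\rho_2$ of $f(w_{H_1\circ f,x}(\xi_i))$. We call $z_{c_1},\dots,z_{c_K}$ the \emph{test variables}. By Lemma \ref{lem:plaque}(1), for every value of $H_2$,
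\begin{equation}\label{eq:close}
f(y_i),f(y_i')\in B(x_{c_i},2\rho_2),\qquad d(y_i,y_i')\le C\delta_2^2 .
\end{equation}
The configuration is \emph{separated} if the $x_{c_i}$ are more than $10\rho_2$ apart. Let $S=\bigcup_if^{-1}(B(x_{c_i},8\rho_2))$. For $y\notin S$, neither $g(y)$ nor $Q(y,\cdot)$ depends on the test variables.

Let $g^\circ$ be obtained from $g$ by setting the test variables to zero, and let $y_i^\circ,y_i'^\circ$ be the corresponding points. They also satisfy \eqref{eq:close}. For the chain started at $y$, let $\kappa(y)\in L^2(m)$ be the density of the law of $X_{L+1}$ restricted to the event that $X_1,\dots,X_L\notin S$. The configuration is \emph{unbalanced} if it is separated and
\begin{equation}\label{eq:unbalanced}
\Big\|\frac1K\sum_{i=1}^K\big(\kappa(y_i^\circ)-\kappa(y_i'^\circ)\big)\Big\|_2>\frac1{10}.
\end{equation}

\medskip
\textbf{Claim 1:} The probability that \eqref{eq:density} holds and a given configuration is unbalanced is at most $e^{-c\Gamma}$.

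\begin{proof}[Proof of Claim 1]
Condition on $H_1$ and on all the variables of $H_2$ except the test variables. This fixes $y_i^\circ$ and $y_i'^\circ$. We may assume that the configuration is separated and that \eqref{eq:density} holds for some value of the test variables. The chain killed upon entering $S$ does not depend on these variables, and its densities are bounded by those of the full chain. Hence $\|\kappa(y)\|_2\le\sqrt\Gamma$ for all $y$ and all values of the test variables.

By (N3), for $f(y)\in B(x_{c_i},2\rho_2)$ we can write
$$
\kappa(y)=k_i\big(\Psi_-(f(y))+\delta_2z_{c_i}\big),
$$
where $k_i$ and $\Psi_-$ do not depend on any test variable. So the vectors $U_i=\kappa(y_i^\circ)-\kappa(y_i'^\circ)$ are independent and have norm at most $2\sqrt\Gamma$. By \eqref{eq:close}, the laws of the two arguments of $k_i$ differ by $O(\delta_2)$ in total variation. Thus $\|\E U_i\|_2\le C\delta_2\sqrt\Gamma$.

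The norm in \eqref{eq:unbalanced} therefore has expectation at most $C\delta_2\sqrt\Gamma+2\sqrt{\Gamma/K}=o(1)$. It changes by at most $4\sqrt\Gamma/K$ when one variable changes. The bounded differences inequality \cite{Mc} gives the bound $e^{-cK/\Gamma}\le e^{-c\Gamma}$.
\end{proof}

By Proposition \ref{prop:density}, Fubini's theorem and Markov's inequality, the following holds with probability at least $1-2\sigma^J$: the bound \eqref{eq:density} is satisfied, and the unbalanced configurations have measure at most $\sigma$. Fix such $H_1,H_2$ from now on.

Call a configuration \emph{regular} if:
\begin{enumerate}
\item[(i)] it is separated;
\item[(ii)] the iterates $g^{-t}$, $1\le t\le n$, of $x$, $x'$ and of all the $y_i,y_i'$ avoid $S$;
\item[(iii)] for the chain started at any $y_i$ or $y_i'$, the probability that $X_t\in S$ for some $1\le t\le L$ is at most $1/20$.
\end{enumerate}

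\medskip
\textbf{Claim 2:} For each pair $(x,x')$, the configuration is regular with probability at least $1/2$ in $(\xi_1,\dots,\xi_K)$.

\begin{proof}[Proof of Claim 2]
By \eqref{eq:close}, $S$ is contained in $\bigcup_jB(y_j,C\rho_2)$, and also in $\bigcup_jB(y'_j,C\rho_2)$. A point which does not depend on $\xi_j$ lies within $C\rho_2$ of $y_j$ with probability $O(\rho_2)$. It remains to consider the returns of $y_i$ near itself, and likewise for $y_i'$. The set of $\xi_i$ with $d(g^{-t}y_i,y_i)\le C\rho_2$ has diameter $O(\rho_2)$, because $g^{-t}$ contracts the local leaf. For forward returns at any time $t\geq1$, Lemma \ref{lem:spread} with $s=2r_0$ and $j=0$ gives the bound $O(\rho_2)$, for each realization of the maps $H_3^{(t)}\circ g$. Using Markov's inequality for (iii), we see that regularity fails with probability at most $C(n+L)K^2\rho_2=O(n\Gamma^{-2})$.
\end{proof}

Consider a regular configuration which is not unbalanced. By (ii) and Lemma \ref{lem:plaque}(2), $d(y_i,y_i^\circ)\le C\sigma^2$. Hence $\|\kappa(y_i)-\kappa(y_i^\circ)\|_1\le C\sigma$, and the same holds for $y_i'$. Together with (iii), this shows that for \emph{every} measurable set $A$ the function $v=Q^{L+1}\mathbf 1_A$ satisfies
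\begin{equation}\label{eq:samefuture}
\Big|\frac1K\sum_{i=1}^K\big(v(y_i)-v(y_i')\big)\Big|\le\frac14 .
\end{equation}

Let $T_1=n+L+1$ and $\Delta(A)=m(A)-\|Q^{T_1}\mathbf 1_A\|_2^2$.

\medskip
\textbf{Claim 3:} If $m(A)\le1/2$, then $\Delta(A)\ge\epsilon^{2d+1}m(A)$.

\begin{proof}[Proof of Claim 3]
Write $\Delta=\Delta(A)$, and $u_t=Q^{n-t}v$ for $0\le t\le n$. These functions take values in $[0,1]$, have integral $m(A)$, and are $C\sigma^{-1}$-Lipschitz. Since $Q$ is a contraction of $L^2$,
$$
\int u_t(1-u_t)\,dm\le\int u_0(1-u_0)\,dm=\Delta .
$$
If $m(A)\le1/(4\Gamma)$, then $u_0\le1/2$ by \eqref{eq:density}, and so $\Delta\ge m(A)/2$. Assume now that $m(A)>1/(4\Gamma)$, and suppose by contradiction that $\Delta<\epsilon^{2d+1}$.

By the Lipschitz bound and the lower bound in \eqref{eq:kernel}, there is a constant $c_1\in(0,1/10)$ such that
$$
u_{t+1}(gx)\ge\tfrac12\ \Rightarrow\ u_t(x)\ge c_1,
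\qquad
u_{t+1}(gx)\le\tfrac12\ \Rightarrow\ u_t(x)\le1-c_1 .
$$
Let $Z=\bigcup_{t=0}^ng^{n-t}\{c_1\le u_t\le1-c_1\}$, so that $m(Z)\le Cn\Delta$. If $x\notin Z$, the numbers $u_t(g^{t-n}x)$ are either all smaller than $c_1$ or all larger than $1-c_1$. If $y$ is on the local leaf of $x$, then $d(g^{-n}x,g^{-n}y)\le C\sigma^2$, so $u_0$ has almost the same value at these two points. Consequently, when $x,y\notin Z$, the values $v(x)$ and $v(y)$ are both smaller than $c_1$ or both larger than $1-c_1$.

Let $B=\{v>1/2\}$. Since $\|v-\mathbf 1_B\|_1\le2\Delta$, we have $1/(5\Gamma)\le m(B)\le3/5$. The relative measure of $B$ in a ball of radius $\epsilon/2$ is a continuous function of the center, with mean $(1+o(1))m(B)$. As $M$ is connected, this mean is attained. Therefore the pairs $x\in B$, $x'\notin B$ with $d(x,x')\le\epsilon$ have measure at least $c\epsilon^{2d}/\Gamma$. By Claim 2, the regular configurations over these pairs have measure at least $c\epsilon^{2d}/(2\Gamma)$.

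By \eqref{eq:ac}, the configurations for which one of the points $x,x',y_i,y_i'$ is in $Z$ have measure at most $CKn\Delta$. The unbalanced ones have measure at most $\sigma$. Both numbers are $o(\epsilon^{2d}/\Gamma)$, because $\epsilon\le\Gamma^{-6}$. So there is a regular configuration which is not unbalanced and has $v(y_i)>1-c_1$ and $v(y_i')<c_1$ for all $i$. This contradicts \eqref{eq:samefuture}.
\end{proof}

The Markov operator $P=(Q^{T_1})^*Q^{T_1}$ is self-adjoint on $L^2(m)$, and $\Delta(A)=\langle\mathbf 1_A,(1-P)\mathbf 1_A\rangle$. Cheeger's inequality \cite{LS} says that if this quantity is at least $h\,m(A)$ whenever $m(A)\le1/2$, then $1-P\ge h^2/8$ on the functions of mean zero. So on these functions $\|Q^{T_1}\|^2\le1-\epsilon^{4d+2}/8$. Since $T_0=\lfloor\epsilon^{-4d-3}\rfloor$ and $T_1=O(n)$, we conclude that
$$
\|Q^{T_0}(x,\cdot)-1\|_2\le C\sigma^{-d/2}\exp\Big(-\frac{c}{\epsilon n}\Big)\le\sigma .
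$$
This proves Proposition \ref{prop:gap}.
\end{proof}

The next statement involves a single noise and does not require $g$ to preserve the volume. We keep the notation $Q$ for the chain associated with $g$ and $H_3$.

\begin{proposition}\label{prop:freeze}
Let $\K'$ be a finite-dimensional family, contained in $\U$ together with a $C^2$-neighborhood of fixed size. Let $I\in\R$ and $\eta>0$. Suppose that $|Q^{T_0}\varphi-I|\le\eta$ on $M$ for every $g\in\K'$. Put $T=n+T_0$. If $\rho_3$ is small enough, there is a value of $H_3$ such that
$$
\Big|\int\varphi\circ(H_3\circ g)^T\,d\nu^{H_3\circ g}_{x,\rho_3}-I\Big|\le5\eta\qquad\text{for all } g\in\K',\ x\in M .
$$
The required smallness depends on $\K'$ only through the size of that neighborhood and the bound on its covering numbers.
\end{proposition}

\begin{proof}
Write $\rho=\rho_3$ and $G=H_3\circ g$. Fix $(g,x)$ for the moment. We reveal the variables of $H_3$ only when they are needed.

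Let $k=\lceil2T\lambda^{-1}\log\Lambda\rceil$. Follow the backward $G$-orbit of $x$ for $k$ steps, revealing the variables whose centers are within $10\rho$ of it. Let $G^\circ$ be obtained by setting all the other variables to zero, and put $\nu^\circ=\nu^{G^\circ}_{x,\rho}$. This measure is determined by the revealed variables. By (N2) and Lemma \ref{lem:plaque}(2),
\begin{equation}\label{eq:past}
\Big|\int\varphi\circ G^T\,d\nu^\circ-\int\varphi\circ G^T\,d\nu^G_{x,\rho}\Big|\le C\Lambda^Te^{-\lambda k}=o(1).
\end{equation}

Now draw points $y_1,\dots,y_{T^2}$ independently from $\nu^\circ$. After each draw, follow the $G$-orbit of the point for $T$ steps and reveal the variables that it uses. At most $CT^3$ variables are revealed altogether. We claim that, conditionally on everything seen before $y_i$ is drawn, the expectation of $\varphi(G^Ty_i)$ is within $2\eta$ of $I$.

To see this, define $X_t=G^ty_i$ for $t\le n$, and continue after time $n$ with independent copies of the noise. By hypothesis, the conditional expectation of $\varphi(X_T)$ is within $\eta$ of $I$. Say that there is a \emph{collision} if, for some $n\le t<T$, the point $g(X_t)$ is within $7\rho$ of the center of a variable revealed before the draw, or within $14\rho$ of $g(X_j)$ for some $j<t$. Until the first collision, each step after time $n$ uses only variables that were never used before. These are independent and have their original law. So we can couple the two processes in such a way that $X_T=G^Ty_i$ when there is no collision. The maps which define $(X_t)$ are conditionally independent of $y_i$. Lemma \ref{lem:spread}, applied to each of their realizations, bounds the probability of a collision by $CT^4\rho=o(1)$. The claim follows.

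By Azuma's inequality, the average of the $\varphi(G^Ty_i)$ is within $3\eta$ of $I$, except with probability $2e^{-cT^2}$. On the other hand, given $H_3$, Chebyshev's inequality shows that this average is within $\eta$ of $\int\varphi\circ G^Td\nu^\circ$ with probability at least $1/2$. Hence
$$
\Big|\int\varphi\circ G^T\,d\nu^\circ-I\Big|\le4\eta
$$
except on a set of values of $H_3$ of probability at most $4e^{-cT^2}$.

Take a net of mesh $\Lambda^{-2T/\theta}$ in $\K'\times M$, for the distances $d_0$ and $d$. It has at most $e^{CT}$ elements. So there is a value of $H_3$ for which the last inequality holds at all of them. By Lemma \ref{lem:plaque}(1), the number $\int\varphi\circ G^Td\nu^G_{x,\rho}$ changes by $O(\Lambda^{-T})$ when $(g,x)$ is replaced by the nearest element of the net. With \eqref{eq:past}, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
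Choose $J$ so that $\K$ has a $\sigma^3$-net for $d_0$ with at most $\sigma^{1-J}$ elements. Then there are $H_1,H_2$ for which the conclusion of Proposition \ref{prop:gap} holds at every element of the net. By \eqref{eq:kernel}, moving $f$ by $\sigma^3$ changes $Q^{T_0}(x,\cdot)$ by at most $CT_0\sigma^2\le\sigma$ in $L^1$. Thus $|Q^{T_0}\varphi-\int\varphi\,dm|\le2\sigma$ for every $f\in\K$.

Apply Proposition \ref{prop:freeze} to $\K'=H_1\circ H_2\circ\K$, with $I=\int\varphi\,dm$ and with $\eta/6$ in place of $\eta$. The covering numbers of $\K'$ are bounded independently of $H_1,H_2$. We obtain $H=H_3\circ H_1\circ H_2$ with $H\circ\K\subset\cO(\varphi,\eta)$. By (N1), $H$ tends to the identity in $C^{q-1}$ as $\rho_1\to0$, and $q$ is arbitrarily large.
\end{proof}

\subsection{Proof of Theorem \ref{teoA}}

Write $\K$ as a finite union of compact sets $\K_i$, each contained in a neighborhood $\U_i$ as in Subsection \ref{sec:reg}. Let $\mathcal V$ be an open neighborhood of the identity in $\diff^r_m(M)$ such that $H\circ\K_i\subset\U_i$ for all $H\in\mathcal V$ and all $i$. For each $i$, $\varphi$ and $\eta$, consider
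$$
\{H\in\mathcal V: H\circ\K_i\subset\cO(\varphi,\eta)\}.
$$
This set is open because $\K_i$ is compact. It is dense by Theorem \ref{teo:main}, applied to the families $H\circ\K_i$. Let $\mathcal R$ be the intersection of these sets over all $i$, a sequence $\eta\to0$, and a countable set of functions $\varphi$ with dense span. Lemma \ref{lem:crit} and Proposition \ref{prop:cons} finish the proof. \qed

\begin{proof}[Proof of Corollary \ref{cor:generic}]
For $r\ge2$, take $\K=\{f\}$ and note that $H\mapsto H\circ f$ is a homeomorphism of $\diff^r_m(M)$. For $r=1$, fix a nonempty open set $O\subset M$. The condition that every leaf of $W^u$ meets $O$ is $C^1$-open, by compactness of $M$ and continuity of compact pieces of leaves. It is dense in $\PH^1_m$ by the case $r=\infty$, since $\diff^\infty_m(M)$ is dense in $\diff^1_m(M)$ \cite{Av}. Let $O$ run over a countable basis.
\end{proof}

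\subsection{Proof of Theorem \ref{teoB}}

For Anosov diffeomorphisms, Propositions \ref{prop:density} and \ref{prop:gap} are replaced by the stability of the spectral gap.

\begin{theorem}[{\cite[Section 2]{GL}}]\label{teo:GL}
Let $f$ be a transitive $C^\infty$ Anosov diffeomorphism. There are $k$, $C$ and $\vartheta<1$ with the following property. If $Q$ is the Markov operator of a random diffeomorphism which is sufficiently $C^k$-close to $f$, then there is a probability $\mu_Q$ such that
$$
\Big|\int\psi\,Q^t\varphi\,dm-\int\psi\,dm\int\varphi\,d\mu_Q\Big|\le C\vartheta^t\|\psi\|_{C^k}\|\varphi\|_{C^k}
$$
for all $t\ge0$ and all smooth $\psi,\varphi$. As the size of the perturbation tends to zero, $\mu_Q$ converges weakly to the SRB measure $\mu_f$.
\end{theorem}

Let $f\in\U$ be a transitive $C^\infty$ Anosov diffeomorphism, and take $q>k+1$. We use only the noise $H_3$, with $g=f$ and $\rho_3\to0$. By (N3), $\|Q(x,\cdot)\|_{C^k}\le C\sigma^{-d-k}$. Theorem \ref{teo:GL} with $\psi=Q(x,\cdot)$ and $t=T_0-1$ shows that $Q^{T_0}\varphi\to\int\varphi\,d\mu_f$ uniformly. By Proposition \ref{prop:freeze} with $\K'=\{f\}$, and the continuity of $g\mapsto\mu_g$, the map $f$ is a $C^\infty$-limit of elements of $\cO(\varphi,\eta)$.

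Smooth diffeomorphisms are dense in $\diff^r(M)$, so each $\cO(\varphi,\eta)$ is open and dense in $\U\cap\diff^r(M)$. We conclude by Lemma \ref{lem:crit} and Proposition \ref{prop:cons}, since the SRB measure has full support. \qed

\subsection{Proof of Theorem \ref{teoC}}

We use three known facts about $C^2$ diffeomorphisms in $\PH^2$.
\begin{itemize}
\item Almost all ergodic components of a Gibbs $u$-state are Gibbs $u$-states \cite[Section 11.2]{BDV}.
\item The set of Gibbs $u$-states is upper semicontinuous in the $C^1$ topology \cite{Ya}.
\item Suppose that $E\oplus F$ is dominated, that $E^u\subset F$, and that every Gibbs $u$-state has only negative exponents along $E$ and only positive exponents along $F$. Then there are finitely many ergodic physical measures, they have absolutely continuous conditional measures on the Pesin unstable manifolds, and the union of their basins has full volume. See \cite{BV} for $F=E^u$ and \cite{MCY} in general.
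\end{itemize}

For a non-uniformly Anosov map $f_0$, the integrals of $\log\|Df_0^N|_E\|$ and $\log\|Df_0^{-N}|_F\|$ are negative for some $N$. This condition is $C^1$-open, so every ergodic conservative $C^2$ map near $f_0$ is non-uniformly Anosov. By Corollary \ref{cor:generic}, it is enough to prove the stated property for a non-uniformly Anosov $f$ which equidistributes towards $m$. Dominated splittings are nested and $E^u$ is expanded, so $E^u\subset F$.

For $g$ near $f$, using the continuations of $E$ and $F$, put
$$
\psi_g=\Big(\chi+\frac1N\log\|Dg^N|_E\|\Big)^++\Big(\chi+\frac1N\log\|Dg^{-N}|_F\|\Big)^+ .
$$
By Kingman's theorem we can fix $\chi>0$ and $N$ with $\int\psi_f\,dm<\chi/100$. If $g$ is $C^1$-close to $f$, all its Gibbs $u$-states $\mu$ are close to $m$. So they satisfy $\int\psi_g\,d\mu<\chi/100$. Applied to the ergodic ones, this verifies the hypothesis of the third fact. It remains to show that any two of the resulting physical measures $\mu_1,\mu_2$ coincide.

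Let $B_g$ be the set where all the forward and backward Birkhoff averages of $\psi_g$ under $g^N$ are at most $\chi/2$. By the maximal ergodic inequality, $\mu_i(B_g)>9/10$. The points of $B_g$ have stable disks tangent to $E$ and unstable disks tangent to $F$, of a size which does not depend on $g$; see \cite{ABV}. Fix, independently of $g$, a finite partition of $M$ into sets with $m$-null boundary and with diameter much smaller than this size. As both $\mu_i$ are close to $m$, some element $P$ of the partition satisfies $\mu_i(P\cap B_g)>0$ for $i=1,2$.

The stable disks of $\mu_2$-typical points of $P\cap B_g$ cross the unstable disk of a $\mu_1$-typical point of $P\cap B_g$. By absolute continuity of the stable lamination, they meet it in a set of positive Lebesgue measure. This set lies in the basin of $\mu_2$, while almost every point of the disk lies in the basin of $\mu_1$. Hence $\mu_1=\mu_2$. Finally, if $g$ preserves $m$, the Birkhoff averages of continuous functions are constant $m$-almost everywhere, so $g$ is ergodic. \qed

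\end{document}
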